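\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Pj{{\mathbb P}}
\def\A{{\mathcal A}}
\def\F{{\mathcal F}}
\def\Sp{\operatorname{Sp}}
\def\SU{\operatorname{SU}}
\def\SO{\operatorname{SO}}
\def\Gr{\operatorname{Gr}}
\def\Fl{\operatorname{Fl}}
\def\Aut{\operatorname{Aut}}
\def\Im{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}

\begin{document}
\title[Barth's theorem for locally symmetric varieties]{Barth's Theorem for Locally Symmetric Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be the quotient of an irreducible bounded symmetric domain of rank~$r$ by a torsion-free lattice. We prove that every smooth subvariety of codimension~$c$ has the rational cohomology of $S$ in degrees $k<r-2c$. For the Siegel space the bound is $k<r-\sqrt r-2c$. Nothing is assumed about the equations or the normal bundle of the subvariety, and $S$ need not be compact.
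\end{abstract}
\maketitle

\section{Introduction}

In low degrees, a smooth subvariety of small codimension in projective space has the cohomology of a complete intersection. Let $\iota:Z\to S$ be the inclusion of a nonempty smooth closed subvariety of pure codimension $c\ge1$ in a smooth complex variety. For $S=\Pj^n$ and $k+2c\le n$, Barth \cite{Ba} proved that
\begin{equation}
\label{P1}
\iota^*:H^k(S,\Q)\to H^k(Z,\Q)\quad\text{is an isomorphism.}
\end{equation}

Sommese \cite{So} extended this to homogeneous spaces, and in particular to the Hermitian symmetric spaces of compact type, see also \cite{KW}. For the Lagrangian Grassmannian of genus $g$ his range is $k+2c\le g$. Debarre \cite{De} treated the flat case, that of abelian varieties, when $Z$ has ample normal bundle. These theorems rest on the positivity of the tangent bundle or of the normal bundle.

Our goal is to prove $(1)$ for the remaining kind of Hermitian locally symmetric space, the quotients $S=\Gamma\backslash D$ of an irreducible bounded symmetric domain. Here the curvature has the opposite sign, and there is no continuous group of automorphisms with which to move $Z$. The Lefschetz theorems of Oda \cite{Od} and Venkataramana \cite{Ve} concern special subvarieties, and assert injectivity when one restricts to all Hecke translates at once. General complete intersections are covered by the hyperplane theorem, cf.\ \cite{MS} for Siegel modular varieties. We know of no published theorem that gives $(1)$ for an arbitrary smooth subvariety. It turns out that the rank of $D$ takes the place of the dimension of $\Pj^n$.

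\begin{thm}
\label{main}
Let $D$ be an irreducible bounded symmetric domain of rank $r$, let $\Gamma\subseteq\Aut(D)^0$ be a torsion-free lattice and set $S=\Gamma\backslash D$. Let $Z\subseteq S$ be a nonempty smooth closed algebraic subvariety of pure codimension $c\ge1$, and let $k\ge0$ satisfy
$$
k+2c<r.
$$
If $D$ is a Siegel space and $k$ is even and positive, assume also that $k+2c<r-\sqrt r$. Then $H^k(S,\Q)\to H^k(Z,\Q)$ is an isomorphism. Moreover, $Z$ is connected and $\pi_1(Z)\to\Gamma$ is surjective.
\end{thm}

For instance, let $\A_g(N)$, $N\ge3$, be the moduli space of principally polarized abelian varieties with level~$N$ structure. In degrees less than $g-\sqrt g-2c$, the rational cohomology of any smooth subvariety of codimension $c$ is the polynomial ring on the odd Chern classes of the Hodge bundle. A bound linear in the rank is the most that one can expect: for $g\ge3$, the smooth subvariety $\A_1(N)\times\A_{g-1}(N)$ has codimension $g-1$ and nonzero $H^1$.

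We begin as in Hartshorne's proof \cite{Ha} of Barth's theorem; related numerical arguments for other ambient spaces are in \cite{AC}, \cite{Pe} and \cite{La}. If $\xi$ is the class of $Z$, then $\iota^*\iota_*\gamma=\xi\gamma$ for $\gamma\in H^k(Z)$. So $\iota^*$ is surjective as soon as
\begin{equation}
\label{P2}
\text{multiplication by $\xi$ is injective on $H^k(Z)$,}
\end{equation}
and
\begin{equation}
\label{P3}
\text{$\iota_*\gamma$ is divisible by $\xi$ for every $\gamma\in H^k(Z)$.}
\end{equation}
In $\Pj^n$, property~$(2)$ is the hard Lefschetz theorem and property~$(3)$ is automatic. In our case $\xi$ and $\iota_*\gamma$ are polynomials in many Chern classes, and both properties need a proof.

Property~$(2)$ will follow from the absence of zero divisors of low degree in the cohomology of the compact dual. Property~$(3)$ is the main point. For unitary groups we prove it by studying the Chern roots of the Hodge bundle with the theory of nilpotent orbits. That argument applies to singular subvarieties too, after resolution, and so the other classical groups can be reached by intersecting $Z$ with a unitary special subvariety.

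We do not know whether the term $\sqrt r$ is needed for the Siegel space, or whether Theorem~\ref{main} holds with integer coefficients.

\section{Notation and known results}

From now on cohomology has complex coefficients unless others are shown. Let $D$ be an irreducible bounded symmetric domain of dimension $n$ and rank $r\ge2$, with compact dual $\check D$. Its lattices are arithmetic \cite{Mar}. Until the proof of Theorem~\ref{main} we take $\Gamma$ to be neat.

Let $S^*$ be the Baily--Borel compactification of $S=\Gamma\backslash D$, set $\partial S=S^*\setminus S$, and let $\bar S\to S^*$ be a smooth projective toroidal compactification. If $S$ is compact, then $\bar S=S^*=S$. We have $\dim\partial S\le n-b$, where $n-b$ is the largest dimension of a proper boundary component of $D$. Theorem~\ref{main} concerns only the domains with $r\ge3$. They are listed below, and for all of them $b\ge r$.

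\medskip
\centerline{{\bf Table 1.} The irreducible domains of rank at least three.}
$$
\begin{array}{llcc}
\text{type}\quad&\text{group}&r&b\\[2pt]
\rm I&\SU(p,q),\ p\le q\quad&p&\quad p+q-1\quad\\
\rm II&\SO^*(2m)&\lfloor m/2\rfloor&2m-3\\
\rm III&\Sp(2g,\R)&g&g\\
\rm VI&E_{7(-25)}&3&17
\end{array}
$$

Set $R^j=H^{2j}(\check D)$ and $R=\bigoplus R^j$. The pairing $R^j\times R^{n-j}\to\C$ is perfect. For $\SU(p,q)$, with $p$ and $q$ in either order, $\check D$ is the Grassmannian of $p$-planes in $\C^{p+q}$ and
\begin{equation}
\label{A1}
R=\C[x_1,\dots,x_p]^{{\mathfrak S}_p}/(h_j:\ j>q).
\end{equation}
Here the $x_i$ are the Chern roots of the dual of the tautological subbundle, and the $h_j$ are the complete symmetric polynomials.

In types II and III, the points of $\check D$ are maximal isotropic subspaces. The ring $R$ is a quotient of
$$
\Omega=\C[s_1,s_3,s_5,\dots],\qquad \deg s_j=j,
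$$
where $s_j$ maps to the $j$-th power sum of the Chern roots of the dual of the tautological subbundle. The map $\Omega\to R$ is bijective in degrees at most $m-1$ and $g$, respectively, cf.\ \cite{Pr}. It follows that
\begin{equation}
\label{A2}
0\ne\alpha\in R^i,\quad 0\ne\eta\in R^j,\quad i+j<r\quad\Longrightarrow\quad\alpha\eta\ne0 .
\end{equation}
This is also true in type VI, where it only says that an ample class has nonzero square.

A homogeneous bundle $\check E$ on $\check D$, given by a representation of the maximal compact subgroup, defines an automorphic bundle $E$ on $S$. It has a canonical extension $\bar E$ to $\bar S$. The first assertion below is due to Mumford \cite{Mu} and the second to Goresky and Pardon \cite{GP}.

\begin{thm}
\label{K1}
There is an injective homomorphism of algebras $R\to H^*(\bar S)$ that sends $c_j(\check E)$ to $(-1)^jc_j(\bar E)$. Every class in its image is the pullback of a class on $S^*$.
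\end{thm}

In this way $R$ acts on the cohomology of any variety over $\bar S$, and we omit the pullback from the notation. The class $\lambda=c_1(\check D)\in R^1$ becomes the pullback of an ample class on $S^*$.

\begin{thm}
\label{K2}
Let $k<r$. Then $H^k(S)$ is zero for odd $k$, and is the image of $R^{k/2}$ for even $k$. Furthermore, $H^k(\Gamma,U)=0$ for every lattice $\Gamma$ and every unitary representation $U$ of $\Gamma$ without nonzero invariant vectors.
\end{thm}

In this generality the Theorem is proved by Bader and Sauer \cite{BS}. The first assertion also follows from older results. For $k<b$, the group $H^k(S)$ is the intersection cohomology of $S^*$. This is $L^2$-cohomology by \cite{Lo} and \cite{SS}, and is computed by the discrete spectrum \cite{BC}. Only the trivial representation contributes below the real rank, see \cite{BW}, Chapter~V. We use the second assertion only for the fundamental group.

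Let $X^\circ\to S$ be a proper morphism from a smooth quasi-projective variety. By a {\it completion\/} of $X^\circ$ we mean a smooth projective compactification $X$ to which the morphism extends as $X\to\bar S$. Then $X\setminus X^\circ$ lies over $\partial S$. The image of $H^k(X)$ in $H^k(X^\circ)$ is the lowest weight part $W_kH^k(X^\circ)$, by \cite{Del}.

\section{Nilpotent Orbits}

\begin{df}
Let $V_\R$ be a finite dimensional real vector space and let $V$ be its complexification. Commuting nilpotent endomorphisms $\omega_1,\dots,\omega_p$ of $V_\R$ {\bf generate a nilpotent orbit} if there are a bilinear form on $V_\R$, for which they are infinitesimal isometries, and a filtration $\F$ of $V$ with $\omega_j\F^a\subseteq\F^{a-1}$, such that $\exp(\sum z_j\omega_j)\F$ is a Hodge structure polarized by the form whenever all $\Im z_j$ are large.

Set $\ell=\omega_1+\dots+\omega_p$. A grading $V=\bigoplus_{j\in\Z}V^j$ is a {\bf Lefschetz grading with center $w$} if every $\omega_i$ has degree~$2$ and $\ell^t:V^{w-t}\to V^{w+t}$ is bijective for all $t\ge0$.
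\end{df}

For $a\ge0$ we write
$$
P_a=\ker\omega_1^{a+1}\big/\left(\ker\omega_1^{a}+\omega_1\ker\omega_1^{a+2}\right).
$$
This is the primitive part of the $a$-th graded piece of the monodromy filtration of $\omega_1$. It records the Jordan blocks of length $a+1$. All the $\omega_j$ act on $P_a$, and $\omega_1$ acts as zero. We collect three standard facts, due to Schmid \cite{Sc}, Cattani and Kaplan \cite{CK} and Cattani, Kaplan and Schmid \cite{CKS}. An exposition of the first two is in \cite{Ca}, Sections 2 and~3.

\begin{prop}
\label{N1}
\mbox{}
\begin{enumerate}
\item[(a)] Nef classes $\omega_1,\dots,\omega_p$ on a connected projective manifold generate a nilpotent orbit on its total real cohomology.
\item[(b)] If $\omega_1,\dots,\omega_p$ generate a nilpotent orbit, then $V$ has a Lefschetz grading, with any prescribed center.
\item[(c)] In that case $\omega_2,\dots,\omega_p$ generate a nilpotent orbit on $P_a$, and any Lefschetz grading of $V$ with center $w$ induces a Lefschetz grading of $P_a$ with center $w-a$.
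\end{enumerate}
\end{prop}
{\it Proof.}
We indicate how these are read off from the references. On a manifold of dimension $d$, let $\F^a=\bigoplus_{j\le d-a}H^{i,j}$. The hard Lefschetz theorem and the Hodge--Riemann relations imply that $\exp(\zeta)\F$ is a polarized Hodge structure for every $(1,1)$-class $\zeta$ with K\"ahler imaginary part. Hence, for a K\"ahler class $\eta$, the filtration $\exp(\sqrt{-1}\,\eta)\F$ gives~(a).

For (b), the $\omega_j$ are morphisms of type $(-1,-1)$ of the limit mixed Hodge structure, whose weight filtration is the monodromy filtration of $\ell$, up to a shift. Deligne's splitting, with the indices reversed and shifted, is the required grading, cf.\ \cite{Ca}, Theorem~3.1.

The first part of (c) is \cite{Sc}, Theorem~6.16, applied in the variable $z_1$ with $z_2,\dots,z_p$ fixed. By \cite{CK}, Theorem~3.3, the monodromy filtration of $\ell$ is also its relative monodromy filtration with respect to that of $\omega_1$. A Lefschetz grading splits the monodromy filtration of $\ell$, so this is the second part. \qed
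\smallskip

In the situation of (a), the grading of (b) is in general not the grading by cohomological degree, since $\ell$ need not be ample. It serves us as a substitute for the decomposition theorem. The idea of such a substitute for nef classes is developed in \cite{AHL}.

Set $x_1=\omega_1$ and $x_j=\omega_j-\omega_{j-1}$ for $j>1$, so that $V$ is a module over $\C[x]=\C[x_1,\dots,x_p]$. We use multi-indices $\alpha\in\Z_{\ge0}^p$, ordered componentwise, with $|\alpha|=\sum\alpha_j$.

\begin{prop}
\label{N2}
Let $\omega_1,\dots,\omega_p$ generate a nilpotent orbit, and let $V$ have a Lefschetz grading with center $w$. Suppose that, for each $j$, the operator $x_j^{n_j+1}$ acts on $V$ as some element of the ideal $(x_1,\dots,x_{j-1})$ of $\C[x]$. Then there are homogeneous generators $v_i$ of the $\C[x]$-module $V$, and multi-indices $a_i$ with
\begin{equation}
\label{N3}
a_i\le(n_1,\dots,n_p),\qquad |a_i|=w-\deg v_i,
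\end{equation}
having the following property. If
$$
z=\sum_i\sum_{\alpha\le a_i}t_{i,\alpha}\,x^\alpha v_i
$$
and the scalars $t_{i,\alpha}$ are not all zero, then $x^{a_i-\alpha}z\ne0$ for some pair $(i,\alpha)$ with $t_{i,\alpha}\ne0$.
\end{prop}
{\it Proof.}
We use induction on $p$. If $p=0$, then $\ell=0$ and $V=V^w$, and any basis will do.

Let $p\ge1$. Since $x_1^{n_1+1}=0$, we have $P_a=0$ for $a>n_1$. On $P_a$ the operator $\omega_j$ equals $x_2+\dots+x_j$, and $x_j^{n_j+1}$ acts as an element of $(x_2,\dots,x_{j-1})$. By Proposition~\ref{N1}(c), the induction hypothesis applies to $P_a$ with center $w-a$. It gives generators of $P_a$ and multi-indices $a_i'\in\Z^{p-1}_{\ge0}$. Lift these generators to homogeneous $v_i\in\ker x_1^{a+1}$ and set $a_i=(a,a_i')$. We do this for every $a$. Then (\ref{N3}) holds. The images of the subspaces $\ker x_1^{a+1}$ filter $V/x_1V$ with successive quotients $P_a$. Thus the $v_i$ generate $V/x_1V$ and, as $x_1$ is nilpotent, they generate $V$.

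Now group the terms of $z$ according to the first entries $a$ of $a_i$ and $e$ of $\alpha$:
$$
z=\sum_{0\le e\le a}x_1^e\,z_{a,e},\qquad z_{a,e}\in\ker x_1^{a+1}.
$$
Say that $(a,e)$ occurs if one of the scalars in $z_{a,e}$ is nonzero. Let $h$ be the largest value of $a-e$ for a pair that occurs, and then let $a$ be least such that $(a,a-h)$ occurs. The operator $x_1^h$ kills the terms with a smaller difference, so
$$
x_1^hz=x_1^a\left(z_{a,a-h}+x_1y\right)
$$
for some $y\in V$. By induction there is a pair $(i,\alpha)$ with $t_{i,\alpha}\ne0$, $a_i=(a,a_i')$ and $\alpha=(a-h,\alpha')$, for which the monomial $\nu$ in $x_2,\dots,x_p$ with exponent $a_i'-\alpha'$ satisfies $\nu z_{a,a-h}\ne0$ in $P_a$. We have $x^{a_i-\alpha}=\nu x_1^h$.

Suppose that $\nu x_1^hz=0$. Then $\nu z_{a,a-h}+x_1\nu y\in\ker x_1^a$. Applying $x_1^{a+1}$ shows that $\nu y\in\ker x_1^{a+2}$. Hence $\nu z_{a,a-h}=0$ in $P_a$, a contradiction. \qed

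\section{Lemmata}

The first Lemma is all that we need to know about the boundary.

\begin{lm}
\label{Q1}
Let $X$ be a completion of $X^\circ\to S$ and let $\kappa\in H^*(X)$ restrict to zero on $X^\circ$. Then $\beta\kappa=0$ for all $\beta\in R^j$ with $j>n-b$.
\end{lm}
{\it Proof.}
By Theorem~\ref{K1}, $\beta$ comes from $H^{2j}(S^*)$. As $H^{2j}(\partial S)=0$, it restricts to zero on $X\setminus X^\circ$, and so on an open neighborhood of this set. That neighborhood and $X^\circ$ cover $X$, so the cup product vanishes. \qed
\smallskip

In the next Lemma we have $r\ge3$, and $\iota:Z\to S$ is a nonempty smooth closed subvariety of pure codimension $c\ge1$. We set $d=n-c$ and choose a completion $\bar Z$.

\begin{lm}
\label{Q2}
Let $j\ge1$ and $k+j+c<r$. Then $H^k(Z)$ is pure of weight $k$, and multiplication by any nonzero $\alpha\in R^j$ is injective on $H^k(Z)$.
\end{lm}
{\it Proof.}
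Embed $S^*$ by a multiple of $\lambda$ and cut $Z$ by $d-k-1$ general hyperplanes. Since $k+1+c<r\le b$, we have $d-k-1>n-b$, and the hyperplanes have no common point on $\partial S$. The section $Z'$ is therefore smooth and projective, of dimension $k+1$. By the Lefschetz hyperplane theorem for smooth quasi-projective varieties, \cite{GM}, Part~II, Section~5.1, the restriction $H^k(Z)\to H^k(Z')$ is bijective. So $H^k(Z)$ is pure, and all its classes extend to $\bar Z$.

Let $0\ne\gamma\in H^k(Z)$. By hard Lefschetz and Poincar\'e duality on $Z'$, there is a $\delta\in H^k(Z)$ with $\int_{Z'}\gamma\delta\lambda\ne0$. For extensions $\bar\gamma$ and $\bar\delta$ to $\bar Z$, this reads
$$
\int_{\bar Z}\bar\gamma\,\bar\delta\,\lambda^{d-k}\ne0 .
$$
By duality in $R$, there is a nonzero $\eta\in R^{k+c}$ such that
$$
\forall\beta\in R^{d-k},\quad\int_{\check D}\eta\,\beta=\int_{\bar Z}\bar\gamma\,\bar\delta\,\beta .
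$$
We have $\alpha\eta\ne0$ by (\ref{A2}). So there is a $\beta\in R^{d-k-j}$ with
$$
0\ne\int_{\check D}\eta\,\alpha\beta=\int_{\bar Z}(\alpha\bar\gamma)\,\bar\delta\,\beta .
$$
Since $d-k-j>n-b$, Lemma~\ref{Q1} shows that $\alpha\bar\gamma$ does not restrict to zero on $Z$. \qed
\smallskip

The last Lemma will let us test divisibility in $\Omega$ with few variables. For $f\in\Omega$, let $f^{(p)}\in\C[x_1,\dots,x_p]$ be obtained by the substitution
\begin{equation}
\label{Q3}
s_j\mapsto2\,(x_1^j+\dots+x_p^j).
\end{equation}
The factor $2$ amounts to a graded automorphism of $\Omega$. Without it, the kernel is spanned by the Schur $Q$-functions of the strict partitions with more than $p$ parts, see \cite{Mac}, III.8. Thus $f\mapsto f^{(p)}$ is injective in degrees less than $\binom{p+2}{2}$. By \cite{Pr}, Theorem~2.11, the image consists of the symmetric polynomials $\phi$ for which $\phi(t,-t,x_3,\dots,x_p)$ is independent of $t$.

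\begin{lm}
\label{Q4}
Let $\xi\ne0$ and $\psi$ be homogeneous elements of $\Omega$ of degrees less than $\binom p2$. If $\xi^{(p)}$ divides $\psi^{(p)}$ in $\C[x]$, then $\xi$ divides $\psi$ in $\Omega$.
\end{lm}
{\it Proof.}
The degree bound gives $\xi^{(p)}\ne0$ and $\xi^{(p-2)}\ne0$. Write $\psi^{(p)}=\xi^{(p)}\phi$; then $\phi$ is symmetric and homogeneous. Setting $x_1=t$ and $x_2=-t$, we get
$$
\psi^{(p-2)}(x_3,\dots,x_p)=\xi^{(p-2)}(x_3,\dots,x_p)\,\phi(t,-t,x_3,\dots,x_p).
$$
So the last factor is independent of $t$, and $\phi=f^{(p)}$ for a homogeneous $f\in\Omega$. Now $(\psi-\xi f)^{(p)}=0$, and the degree bound gives $\psi=\xi f$. \qed

\section{Divisibility}

In this section $p,q\ge2$ are in either order. Let $D_{p,q}$ be the domain of positive $p$-planes for a Hermitian form of signature $(p,q)$, and let $Y$ be its quotient by a neat arithmetic lattice in $\SU(p,q)$. Here $n=pq$ and $b=p+q-1$.

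Let $A$ be the automorphic bundle defined by the tautological subbundle. By Theorem~\ref{K1}, the $x_i$ of (\ref{A1}) become the Chern roots of $\bar A$, and $c_1(\bar A)$ is a positive multiple of $\lambda$. The bundle $\bar A$ is nef. This is the usual semipositivity of Hodge bundles, and it may be seen as follows. The invariant metric on $A$ has Griffiths semipositive curvature. It and its dual have logarithmic growth along the boundary \cite{Mu}. Hence the induced metric on ${\mathcal O}_{\Pj(\bar A)}(1)$ has plurisubharmonic weights with zero Lelong numbers, and nefness follows from \cite{Dem}.

\begin{thm}
\label{T1}
Let $X^\circ$ be a smooth connected quasi-projective variety with $\dim X^\circ\ge pq-c$. Let $X^\circ\to Y$ be proper and generically finite onto its image. Let $\xi\ne0$ and $\psi$ be homogeneous symmetric polynomials in $x_1,\dots,x_p$, of degrees $j$ and $j+k/2$, where $k\ge0$ is even and
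$$
k+j\le q-c .
$$
If $\xi\gamma=\psi$ in $H^*(X^\circ)$ for some $\gamma\in W_kH^k(X^\circ)$, then $\xi$ divides $\psi$ in $\C[x]$.
\end{thm}
{\it Proof.}
Let $X$ be a completion and let $\bar\gamma\in H^k(X)$ extend $\gamma$. The class
\begin{equation}
\label{T2}
\kappa=\xi\bar\gamma-\psi\cdot1
\end{equation}
restricts to zero on $X^\circ$.

Let $\Fl\to X$ be the bundle of complete flags of quotients of $\bar A$, and set $V=H^*(\Fl)$. Let $\omega_i$ be the first Chern class of the universal quotient of rank $i$, for $1\le i\le p$. These classes are nef, and their differences $x_i=\omega_i-\omega_{i-1}$ are the Chern roots of $\bar A$. Set
$$
n_i=p+q-i,\qquad M=\sum_{i=1}^pn_i=pq+\binom p2,\qquad w=\dim\Fl\ge M-c .
$$

We record three properties of the $\C[x]$-module $V$. First, by (\ref{A1}),
$$
\prod_{e\le i}(1-x_et)^{-1}=\Big(\sum_{e\le q}h_et^e\Big)\prod_{e>i}(1-x_et)
$$
has degree at most $n_i$ in $t$. Comparing coefficients of $t^{n_i+1}$, we see that $x_i^{n_i+1}$ acts as an element of $(x_1,\dots,x_{i-1})$.

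Second, Lemma~\ref{Q1} shows that $\kappa$ is killed by the homogeneous symmetric polynomials of degree greater than $pq-(p+q-1)$. Since $p\ge2$, these include all those of degree at least $pq-q$. As a module over the symmetric polynomials, $\C[x]$ is generated in degrees at most $\binom p2$. Hence, in $V$,
\begin{equation}
\label{T3}
x^\alpha\kappa=0\quad\text{whenever }|\alpha|\ge M-q .
\end{equation}

Third, $\ell=\sum\omega_i$ satisfies $\ell^{w+1}=0$ and $\ell^w\ne0$. Indeed, $\omega_p$ comes from a nef and big class on $X$, and $\ell-\omega_p$ is nef and is ample on the fibers. So all the terms in the binomial expansion of $\ell^w$ are nonnegative, and the one containing $\omega_p^{\dim X}$ is positive.

We now discard the cohomological grading of $V$. By Proposition~\ref{N1} there is a Lefschetz grading $V=\bigoplus V^e$ with center $w$, and all degrees in $V$ will refer to it. Since $\ell^{w+1}=0$, the degrees lie between $0$ and $2w$. Since $\ell^w\cdot1\ne0$, the component $u\in V^0$ of the class $1$ is nonzero. Let $\gamma'$ be the component of $\bar\gamma$ in $V^k$ and let $\kappa'$ be that of $\kappa$ in $V^{k+2j}$. The $x_i$ have degree $2$, so (\ref{T2}) gives
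$$
\kappa'=\xi\gamma'-\psi u ,
$$
and (\ref{T3}) holds for $\kappa'$ as well.

Take generators $v_i$ and multi-indices $a_i$ as in Proposition~\ref{N2}. Write $\gamma'=\sum f_iv_i$ with homogeneous polynomials $f_i$, where $f_i=0$ unless $2\deg f_i+\deg v_i=k$. Write $u=\sum u_iv_i$ with scalars $u_i$, where $u_i=0$ unless $\deg v_i=0$. Then
\begin{equation}
\label{T4}
\kappa'=\sum_i(\xi f_i-u_i\psi)\,v_i .
\end{equation}
If a monomial $x^\alpha$ occurs in $\xi f_i-u_i\psi$, then $\deg v_i\le k$ and $|\alpha|=j+(k-\deg v_i)/2$. Therefore
\begin{equation}
\label{T5}
|\alpha|+\deg v_i\le j+k\le q-c .
\end{equation}
By (\ref{N3}), the entries of $(n_1,\dots,n_p)-a_i$ are nonnegative and add up to
$$
M-w+\deg v_i\le c+\deg v_i .
$$
Each of $n_1,\dots,n_p$ is at least $q$, so every entry of $a_i$ is at least $q-c-\deg v_i\ge|\alpha|$. Thus $\alpha\le a_i$, and Proposition~\ref{N2} applies to the sum (\ref{T4}).

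Suppose that the polynomials $\xi f_i-u_i\psi$ are not all zero. Then $x^{a_i-\alpha}\kappa'\ne0$ for some pair $(i,\alpha)$ satisfying (\ref{T5}). But
$$
|a_i-\alpha|=w-\deg v_i-|\alpha|\ge(M-c)-(q-c)=M-q ,
$$
which contradicts (\ref{T3}). Hence $\xi f_i=u_i\psi$ in $\C[x]$ for all $i$. Some $u_i$ is nonzero because $u\ne0$, and so $\xi$ divides $\psi$. \qed

\section{The Restriction Map}

In types II and III we need a map from a unitary variety to $S$. Let $U$ and $U^\vee$ be isotropic subspaces of dimension $p+q$ in duality, and let $L_0$ be a maximal isotropic subspace of $(U\oplus U^\vee)^\perp$. For a $p$-plane $L\subseteq U$, let $L^\perp\subseteq U^\vee$ be its annihilator. We call a map
\begin{equation}
\label{E1}
\Gr(p,U)\to\check D,\qquad L\mapsto L\oplus L^\perp\oplus L_0
\end{equation}
a {\it standard embedding}. The bundles $L^\vee$ and $(L^\perp)^\vee=U/L$ have the same odd power sums of Chern roots. So the map induced by (\ref{E1}) on cohomology is the substitution (\ref{Q3}).

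\begin{prop}
\label{E2}
Let $p,q\ge2$. Let $D$ be of type {\rm III} with $p+q=g$, or of type {\rm II} with $p+q\le m-2$. Then there are a quotient $Y$ of $D_{p,q}$ by a neat arithmetic lattice in $\SU(p,q)$ and a morphism $\varphi:Y\to S$, induced by a homomorphism of groups and a standard embedding. In particular, $\varphi^*f=f^{(p)}$ in $H^*(Y)$ for all $f\in\Omega$.
\end{prop}

This is a consequence of the classification of arithmetic groups, and we verify it in the Appendix. We can now assemble the
\smallskip

{\it Proof of Theorem~\ref{main}.}
We have $r\ge3$. For the assertion on cohomology we may use complex coefficients. We may also replace $\Gamma$ by a normal subgroup of finite index and $Z$ by its inverse image, and then take invariants. So assume that $\Gamma$ is neat and, in type~I, that it lifts to a neat lattice in $\SU(p,q)$.

By Theorem~\ref{K2}, the class $\iota_*1$ is the image of some $\xi\in R^c$. It is nonzero by Lemma~\ref{Q1}, because $\lambda^{n-c}$ has positive degree on the closure of $Z$ in $\bar S$ and $n-c>n-b$. The same is true for each component of $Z$. By Lemma~\ref{Q2}, in degree zero, the class of one component has nonzero restriction to any other, so the two cannot be disjoint. Hence $Z$ is connected, which settles $k=0$.

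Lemma~\ref{Q2}, with $j=c$, gives property~$(2)$ and shows that $H^k(Z)$ is pure. For $\gamma\in H^k(Z)$ we have the self-intersection formula $\iota^*\iota_*\gamma=\xi\gamma$. If $k$ is odd, then $H^k(S)=0$ and $H^{k+2c}(S)=0$ by Theorem~\ref{K2}. So $\xi\gamma=0$ and $\gamma=0$, as required.

Let $k$ be even and positive. Then $r\ge5$ and $D$ is of type I, II or III. By Lemma~\ref{Q2}, a nonzero element of $R^{k/2}$ does not kill $1\in H^0(Z)$. Thus $\iota^*$ is injective. Given $\gamma\in H^k(Z)$, Theorem~\ref{K2} provides a $\psi\in R^{c+k/2}$ with image $\iota_*\gamma$, and
\begin{equation}
\label{E3}
\xi\gamma=\psi\quad\text{in }H^*(Z).
\end{equation}
It remains to show that $\psi=\xi f$ for some $f\in R^{k/2}$. Indeed, we then have $\xi(\gamma-f)=0$ on $Z$, and $\gamma=\iota^*f$ by property~$(2)$.

In type I we have $k+2c<p\le q$. We regard $\xi$ and $\psi$ as symmetric polynomials and apply Theorem~\ref{T1} to $X^\circ=Z$, with $j=c$. The quotient $f=\psi/\xi$ is a symmetric polynomial, and we are done.

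In types II and III we regard $\xi$ and $\psi$ as elements of $\Omega$. In type II take $p=q=r-1$, and in type III take $p=\lfloor\sqrt r\rfloor+1$ and $q=r-p$. In both cases
\begin{equation}
\label{E4}
k+2c\le q,\qquad k+2c<p(p-1).
\end{equation}
For type III, this is where the hypothesis $k+2c<r-\sqrt r$ is used. Let $\varphi:Y\to S$ be as in Proposition~\ref{E2}.

By (\ref{E4}) the polynomial $\xi^{(p)}$ is nonzero, and its degree $c$ is at most $q$. So it is nonzero in the ring (\ref{A1}), and it has nonzero product on $\bar Y$ with some element of that ring of degree $pq-c$. As $c<p+q-1$, Lemma~\ref{Q1} gives $\varphi^*\xi\ne0$ in $H^*(Y)$. Therefore $\varphi^{-1}(Z)$ is not empty. It is locally defined by $c$ equations, so its components have dimension at least $pq-c$.

Let $X^\circ$ be a resolution of singularities of one of these components. It maps to both $Y$ and $Z$. The pullback of $\gamma$ lies in $W_kH^k(X^\circ)$, and (\ref{E3}) pulls back to $\xi^{(p)}\gamma=\psi^{(p)}$. By Theorem~\ref{T1} and the first inequality in (\ref{E4}), $\xi^{(p)}$ divides $\psi^{(p)}$. By Lemma~\ref{Q4} and the second inequality, $\xi$ divides $\psi$. This proves $(1)$.

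Finally we return to the original lattice $\Gamma$. We have $\iota^*\iota_*1\ne0$, since this holds on a finite cover. Let $\Lambda\subseteq\Gamma$ be the image of $\pi_1(Z)$, and suppose that $\Lambda\ne\Gamma$. Let $U$ be the orthogonal complement of the $\Gamma$-invariant vectors in $\ell^2(\Gamma/\Lambda)$. The projection $v\in U$ of the characteristic function of the trivial coset is nonzero and $\Lambda$-invariant. So it defines a class in $H^0(Z,U)$. As $S$ is a classifying space for $\Gamma$, Theorem~\ref{K2} gives $H^{2c}(S,U)=0$. Hence
$$
(\iota^*\iota_*1)\,v=\iota^*\iota_*v=0\quad\text{in }H^{2c}(Z,U).
$$
The inner product with $v$ is a map of local systems $U\to\C$ on $Z$. Applying it, we get $\iota^*\iota_*1=0$, a contradiction. \qed

\section{Appendix: Unitary subgroups of arithmetic groups}

We prove Proposition~\ref{E2}. The lattice $\Gamma$ comes from an absolutely almost simple group over a totally real field $F$, which is noncompact at exactly one real place $v_0$. In types II and III this group is isogenous to $\SU(h)$. Here $h$ is a form over a quaternion algebra $B$ with center $F$, with respect to the canonical involution, see \cite{PR}, Section~2.3.

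In type III the form $h$ is Hermitian of rank $g$, and $B$ splits at $v_0$. We allow $B=M_2(F)$. Choose an orthogonal basis $e_1,\dots,e_g$, with $h(e_i,e_i)=d_i\in F^\times$. Scaling $e_i$ multiplies $d_i$ by a reduced norm, and reduced norms take both signs at $v_0$. So we may assume that exactly $p$ of the $d_i$ are positive at $v_0$. By density there is a pure quaternion $\mu\in B$ with $\mu^2<0$ at $v_0$.

In type II we have $m\ge6$ and $h$ is skew-Hermitian of rank $m$. The algebra $B$ is ramified at $v_0$. At the other real places it splits, and $h$ corresponds to a definite quadratic form. Let $\mu$ be any nonzero value $h(e,e)$, a pure quaternion. Let $d\in F^\times$ be positive at the real places other than $v_0$. We claim that every nondegenerate subform $h'$ of $h$ of rank at least $3$ represents $d\mu$.

The form $h'\perp\langle-d\mu\rangle$ has rank at least $4$, so it contains a hyperbolic plane at every finite place and at $v_0$. It does so at the other real places too, because there $h'$ and $\langle d\mu\rangle$ are definite of the same sign. By Kneser's Hasse principle for skew-Hermitian forms of rank at least $3$, it is isotropic over $F$; for these facts see \cite{Sch}, Chapter~10, Sections 3 and~4. This proves the claim. Applying it repeatedly, we find orthogonal vectors $e_1,\dots,e_{p+q}$ with $h(e_i,e_i)=d_i\mu$, where exactly $p$ of the $d_i$ are positive at $v_0$. This is possible because $p+q\le m-2$.

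In both cases set $K=F(\mu)$, and let $H$ be the special unitary group of the Hermitian form $\langle d_1,\dots,d_{p+q}\rangle$ over $K$. It acts $B$-linearly on the span of the $e_i$ and trivially on the orthogonal complement. Thus $H$ is an $F$-subgroup of $\SU(h)$. It is $\SU(p,q)$ at $v_0$, and it is compact at the other real places.

The complexified standard representation at $v_0$ restricts to $H$ as $U\oplus U^\vee$ plus a trivial summand. Consider the complex structure that acts on $e_i$ by $\mu/\sqrt{-\mu^2}$ times the sign of $d_i$, extended compatibly with $h$ to the orthogonal complement. Up to an overall sign it is a point of $D$, and it normalizes $H$ and induces a Cartan involution of $H$ at $v_0$. The orbit of this point is a holomorphically embedded copy of $D_{p,q}$, given by (\ref{E1}) after possibly interchanging $U$ and $U^\vee$.

A sufficiently small neat arithmetic subgroup of $H$ maps into $\Gamma$. We obtain a holomorphic map $\varphi:Y\to S$, which is algebraic by \cite{Bo}. The pullback of an automorphic bundle is the automorphic bundle of the restricted representation, and so $\varphi^*f=f^{(p)}$. \qed

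\end{document}
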